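\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[left=3.2cm,right=3.2cm,top=3cm,bottom=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\wE}{\widetilde{\mathbb{E}}}
\newcommand{\wP}{\widetilde{\mathbb{P}}}

\title{Area near the boundary and near fractal curves\\ in Liouville quantum gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-1cm}

\begin{abstract}
We study the area of the $\epsilon$-neighbourhood of a curve in a $\gamma$-Liouville quantum gravity surface, for every $\gamma\in(0,2)$. Both the area and the distance are the quantum ones.
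When the curve is the boundary, we prove that the rescaled area measure of the neighbourhood converges almost surely to a constant multiple of the quantum boundary length. This extends a theorem of Le Gall on the Brownian disk, which is the case $\gamma=\sqrt{8/3}$.
When the curve is independent of the surface and self-similar with stationary increments, we prove convergence in probability to a Gaussian multiplicative chaos on the curve, whose parameter is given by the KPZ relation. This relation therefore holds for Minkowski contents, and not only for dimensions.
The results are applied to SLE$_\kappa$ for all $\kappa\in(0,8)$. In particular, the quantum length and the quantum natural time of SLE are Minkowski contents.
\end{abstract}

\section{Introduction}

Liouville quantum gravity (LQG) is a family of random surfaces indexed by $\gamma\in(0,2)$. Such a surface is described by a variant $h$ of the Gaussian free field (GFF) on a planar domain. It carries an area measure $\mu_h$ and a boundary length measure \cite{DS11}. It also carries a distance $D_h$ \cite{DDDF20,GM21}, for which its Hausdorff dimension is a number $d=d_\gamma>2$. Curves drawn on the surface have natural measures too, such as the quantum length of a simple SLE \cite{S16} and the quantum natural time of a non-simple one \cite{DMS21}. All these measures are constructed through a conformal embedding, and the distance plays no part in their definition.

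In this paper we ask whether they can be recovered by Minkowski's method. Given a curve $X$, does the area measure of $\{z:D_h(z,X)<\epsilon\}$, divided by a power of $\epsilon$, converge to the natural measure on $X$?

Gwynne and Miller \cite{GM21} raised the corresponding question for the area measure itself. Gwynne and Sung \cite{GS24} answered it, by showing that normalised covering numbers converge in probability to $\mu_h$. For sets of lower dimension, the KPZ relation of Duplantier and Sheffield \cite{DS11} and its metric version by Gwynne and Pfeffer \cite{GP22} give the dimension, but not the content. The only case we know in which the question has been settled is the boundary of the Brownian disk, that is $\gamma=\sqrt{8/3}$ and $d=4$. There, Theorem 3 of Le Gall \cite{L19} shows that $\epsilon^{-2}$ times the area of the $\epsilon$-neighbourhood of the boundary converges to the perimeter. See also Metz-Donnadieu \cite{M24} for the Hausdorff measure of this boundary. Both works use the encoding by the Brownian snake, which is not available for other values of $\gamma$.

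Our first result, Theorem \ref{thm:boundary}, extends Le Gall's theorem to all $\gamma\in(0,2)$. The normalisation is exactly $\epsilon^{d/2}$ and the convergence is almost sure.

Our second result, Theorem \ref{thm:curve}, concerns a self-similar curve with stationary increments that is independent of the field. The limit is then a multiplicative chaos on the occupation measure of the curve. We do not assume that the curve has a Euclidean Minkowski content. Theorem \ref{thm:sle} deduces the result for SLE$_\kappa$, with no relation imposed between $\kappa$ and $\gamma$. When $\kappa=\gamma^2$ or $\kappa=16/\gamma^2$, Proposition \ref{prop:matched} gives almost sure convergence to the quantum length or to the quantum natural time.

The method comes from Ged's study of the area near the root of a growth-fragmentation \cite{G19}, which recovers Le Gall's theorem in three steps. The area is written as a sum of rescaled independent copies of itself. Its expectation is computed along a distinguished lineage, the spine. The sum is then compared with its compensator through a moment of order slightly larger than one. For general $\gamma$ no growth-fragmentation is known to describe the distances. We obtain the independent copies from the Markov property of the field on small discs, and the circle average process at a typical point serves as the spine. As in \cite{G19}, the limiting constant involves a negative moment of a distance.

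Some other ideas are borrowed. The use of renewal theory together with a law of large numbers goes back to Nerman \cite{N81}, and was applied to Minkowski contents of random fractals by Gatzouras \cite{Ga00}. Rooting a chaos at a typical point is classical, see \cite{DS11,B17}. Expressing self-similarity from a typical point of a fractal is due to Z\"ahle \cite{Z88}.

The paper is organised as follows. Section 2 describes the setting and records how the area near a curve behaves under scaling. The results are stated in Section 3. Section 4 proves Theorem \ref{thm:boundary}, treating first the expectation and then the fluctuations. Section 5 proves Theorem \ref{thm:curve}. Section 6 contains the applications to SLE.

\section{Liouville quantum gravity}

Fix $\gamma\in(0,2)$, and let $Q:=2/\gamma+\gamma/2$ and $\xi:=\gamma/d$. We write $\Hh$ for the upper half-plane, $\D$ for the unit disc and $B(x,r)$ for an open Euclidean disc. The letter $C$ denotes constants that may change from line to line.

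\paragraph{The two settings.}
In the \emph{boundary setting}, $h$ is a free boundary GFF on $\Hh$. We put $v:=2$, $\delta:=1$, $X:=\R$ and $U:=\Hh$, and $\m$ is the Lebesgue measure on $\R$. In this setting the discs on which we average or decompose the field have real centres and are intersected with $\Hh$.

In the \emph{bulk setting}, $h$ is a whole-plane GFF and $v:=1$. We are given $\delta\in[1,2)$ and a continuous random curve $\eta:\R\to\C$, independent of $h$, with $\eta(0)=0$. Write $\T_s\eta:=\eta(s+\cdot)-\eta(s)$ and $\Theta_t\eta:=e^t\eta(e^{-\delta t}\cdot)$. We assume the following.
\begin{enumerate}[label=(A\arabic*)]
\item For all $s,t\in\R$, the curves $\T_s\eta$ and $\Theta_t\eta$ have the law of $\eta$.
\item Almost surely $|\eta(s)|\to\infty$ as $|s|\to\infty$, and $\E|\eta(1)|^p<\infty$ for all $p>-\delta$.
\end{enumerate}
We put $X:=\eta(\R)$ and $U:=\C\setminus X$, and $\m$ is the image of the Lebesgue measure under $\eta$. Kolmogorov's criterion gives $\E\sup_{[0,1]}|\eta|^2<\infty$. Cutting $\eta([0,1])$ into $n$ pieces shows that its expected Lebesgue measure is $O(n^{1-2/\delta})$. Hence $X$ is Lebesgue-null and $\mu_h(X)=0$. Moreover $\iint_{[0,1]^2}|\eta(s)-\eta(s')|^{-p}\dd s\,\dd s'$ has finite mean for $p<\delta$, so $\m$ has locally finite $p$-energy.

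\paragraph{The field.}
Let $h_r(x)$ be the average of $h$ on $\partial B(x,r)$. We normalise $h$ by $h_1(0)=0$ and set $h^{x,r}:=h(x+r\,\cdot)-h_r(x)$. On $\D$, the covariance is $-\log|z-w|$ in the bulk setting and $-\log|z-w|-\log|z-\bar w|$ in the boundary setting. We use two standard facts, for which we refer to \cite{BP}.
\begin{enumerate}[label=(F\arabic*)]
\item The field $h^{x,r}$ has the law of $h$. If $B(x,r)\subset\D$, then $h_r(x)$ is centred Gaussian with variance $v\log(1/r)$ and is independent of $h^{x,r}|_\D$.
\item Let $B(x_j,r)$ be disjoint discs in $\D$, and let $\mathcal F$ be generated by the field outside them. Then $h^{x_j,r}=\mathring h_j+\hh_j$ on $\D$. The $\mathring h_j$ are i.i.d.\ GFFs with zero boundary condition on the unit circle, independent of $\mathcal F$. The $h_r(x_j)$ and the $\hh_j$ are $\mathcal F$-measurable. Each $\hh_j$ is harmonic (after reflection, in the boundary setting) and vanishes at $0$, and $\sup_{\frac12\D}|\hh_j|$ has a Gaussian tail.
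\end{enumerate}

\paragraph{Area and distance.}
The measure $\mu_\phi$ and the length metric $D_\phi$ are defined whenever $\phi$ is a GFF plus a possibly random continuous function. They have the following properties.
\begin{enumerate}[label=(L\arabic*)]
\item For $V$ open, $\phi|_V$ determines $\mu_\phi|_V$ and the internal metric $D_\phi(\cdot,\cdot\,;V)$. Adding a continuous function $f$ to $\phi$ multiplies the area element by $e^{\gamma f}$ and the length element by $e^{\xi f}$. A conformal map $\psi$ sends the area and distance of $\phi\circ\psi+Q\log|\psi'|$ to those of $\phi$ \cite{DS11,GM21,GM21b}. This holds for all $\psi$ simultaneously \cite{SW16,D26}.
\item Let $E$ be a compact subset of the open domain of $h$. Then $\E\mu_h(E)^p<\infty$ for $0<p<4/\gamma^2$ \cite{RV14}. For small $s>0$, the variable $\inf_{z\in E}D_h(z,\partial B(z,s))$ has negative moments of all orders \cite[Proposition 3.1]{DFGPS20}. (That reference treats the whole-plane GFF. Near $E$, any other GFF differs from it by a continuous Gaussian function.)
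\item The metric $D_h$ induces the Euclidean topology. In the boundary setting it extends continuously to a metric on $\overline\Hh$ that induces the Euclidean topology \cite{HM22}.
\end{enumerate}

\paragraph{The measure on the curve.}
Let $\lambda$ be the smaller root of the KPZ equation $\lambda Q-v\lambda^2/2=\delta$, and set
\[
a:=\frac{\gamma-\lambda}{\xi}=d-\frac\lambda\xi>0,\qquad b:=Q-v\lambda>0 .
\]
In the boundary setting, $\lambda=\gamma/2$, $a=d/2$ and $b=Q-\gamma$. Since $v\lambda^2/2<\delta$, the multiplicative chaos
\[
\nu_h(\dd x):=\lim_{r\to0}r^{v\lambda^2/2}e^{\lambda h_r(x)}\m(\dd x)
\]
is well defined. It is locally determined by the field, has no atoms, has support $X$, and has mean $\m$ on $\D$ \cite{RV14,B17}. Moreover $\nu_{h+f}=e^{\lambda f}\nu_h$ for continuous $f$. In the boundary setting $\nu_h$ is the quantum boundary length, and its mass on a bounded interval has moments of every order $0<p<4/\gamma^2$.

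\paragraph{The distance to the curve.}
For $z\in U$, let $\rho_\infty(z)$ be the supremum of $D_h(z,U\setminus E;U)$ over compact sets $E\subset U$. This is our definition of $D_h(z,X)$. It is conformally invariant, and it agrees with the usual one when the metric extends continuously to $X$ and has bounded balls.

We need local approximations of $\rho_\infty$. Let $R(z)$ be the Euclidean distance from $z$ to $X$. For an integer $K\ge2$, put $U_z:=U\cap B(z,KR(z))$ and
\begin{gather*}
\rho_K^+(z):=\lim_{n\to\infty}D_h\big(z,\{R\le1/n\};U_z\big),\qquad
\Gamma_K(z):=D_h\big(z,\{w:|w-z|\ge KR(z)/2\};U_z\big),\\
\rho_K^-:=\min(\rho_K^+,\Gamma_K),\qquad \rho_0(z):=D_h\big(z,\partial B(z,R(z)/2)\big).
\end{gather*}
A path that leaves every compact subset of $U$ either approaches $X$ inside $U_z$ or first crosses the circle in the definition of $\Gamma_K$. Therefore
\begin{equation}\label{eq:sandwich}
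\rho_0\le\rho_K^-\le\rho_\infty\le\rho_K^+ .
\end{equation}
From now on $\rho$ stands for one of the functions $\rho_K^\pm$, and
\[
y_0:=\frac1{20K},\qquad M_\epsilon(\dd z)=M^h_\epsilon(\dd z):=\epsilon^{-a}\ind_{\{\rho(z)<\epsilon\}}\mu_h(\dd z),\qquad \chi(u):=e^{(\gamma-\lambda)u}\ind_{\{u<0\}}.
\]
Since $\rho\ge\rho_0$, a compact subset of $U$ has no $M_\epsilon$-mass once $\epsilon$ is small enough.

The next lemma, combined with (F2), replaces the Markov-branching property of \cite[Lemma 1]{G19}.

\begin{lem}\label{lem:scaling}
(i) Let $x\in X$, $r>0$ and $S:=h_r(x)+Q\log r$. Denote with a prime the objects built from the field $h^{x,r}$, the set $(X-x)/r$ and the measure $r^{-\delta}\m(x+r\,\cdot)$. Almost surely, for all Borel sets $E$ and all $\epsilon>0$, we have $\nu_h(x+rE)=e^{\lambda S}\nu'(E)$ and
\begin{equation}\label{eq:scaling}
M_\epsilon(x+rE)=e^{\lambda S}M'_{\epsilon e^{-\xi S}}(E)=e^{\lambda S}\int_E\chi\big(S+\xi^{-1}\log(\rho'/\epsilon)\big)(\rho')^{-a}\,\dd\mu' .
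\end{equation}
(ii) If $f$ is continuous and $|f-k|\le\tau$ on $\bigcup_{z\in E}U_z$, for constants $k$ and $\tau$, then
\begin{equation}\label{eq:weyl}
e^{\lambda k-2\gamma\tau}M^h_{\epsilon e^{-\xi(k+\tau)}}(E)\le M_\epsilon^{h+f}(E)\le e^{\lambda k+2\gamma\tau}M^h_{\epsilon e^{-\xi(k-\tau)}}(E).
\end{equation}
\end{lem}

\begin{proof}
By (L1), the map $z\mapsto x+rz$ multiplies areas by $e^{\gamma S}$ and distances by $e^{\xi S}$. Together with $\xi a=\gamma-\lambda$, this gives \eqref{eq:scaling}. The identity for $\nu_h$ follows from its definition and from $\delta+v\lambda^2/2=\lambda Q$. In (ii), areas are multiplied by a factor between $e^{\gamma(k\pm\tau)}$, and $\rho$ by a factor between $e^{\xi(k\pm\tau)}$.
\end{proof}

\begin{lem}\label{lem:soft}
(i) Let $O$ be open. If $M_\epsilon^h\to c\,\nu_h$ vaguely on $O$, almost surely or in probability, then $M^{h+f}_\epsilon\to c\,\nu_{h+f}$ in the same sense for every random function $f$ that is continuous on $O$.

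(ii) Let $g$ be a field that equals $h-v\lambda\log|\cdot|$ outside $\D$. Almost surely, for the field $g$, both $\rho_K^+$ and $\rho_K^-$ converge pointwise to $\rho_\infty$ as $K\to\infty$.
\end{lem}

\begin{proof}
(i) After extracting a subsequence if necessary, we may fix $\epsilon_n\to0$ and a realisation such that $M^h_{\epsilon_ne^q}\to c\,\nu_h$ for every rational $q$. By a partition of unity, it suffices to consider a nonnegative test function near whose support $|f-k|\le\tau$, where $\tau$ is small and $\xi(k\pm\tau)$ are rational. Only points with small $R(z)$ contribute, so \eqref{eq:weyl} applies. It remains to let $\tau\to0$.

(ii) By (L1), the $D_g$-distance across the annulus $\{r<|w|<2r\}$, for $r\ge1$, is at least
\[
2^{-\xi v\lambda}\exp\big(\xi(b\log r+h_r(0))\big)\,L_r ,
\]
where $L_r$ is the distance across $\{1<|w|<2\}$ for $h^{0,r}$. By (F1) and (L3), $L_r$ is positive and its law does not depend on $r$. The variance of $h_r(0)$ is $v\log r$, so the lower bound tends to infinity in probability. Hence, almost surely, $\Gamma_K(z)\to\infty$ for every $z$. As soon as $\Gamma_K(z)>\rho_\infty(z)$, \eqref{eq:sandwich} forces $\rho_K^-(z)=\rho_K^+(z)$. If $\rho_\infty(z)=\infty$, then $\rho_K^-(z)=\Gamma_K(z)\to\infty$.
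\end{proof}

\paragraph{The spine.}
Let $Y_t:=\sqrt v\,B_t-bt$, where $B$ is a standard Brownian motion, and let $p_t$ be the density of $Y_t$. We shall use the classical formula
\begin{equation}\label{eq:green}
\int_0^\infty p_t(u)\,\dd t=b^{-1}\min\big(1,e^{-2bu/v}\big).
\end{equation}
It implies that
\begin{equation}\label{eq:renewal}
\int_0^\infty\E\chi(Y_t+w)\,\dd t\le\frac1{b(\gamma-\lambda)},\qquad\text{with equality if }w\ge0 .
\end{equation}

\section{Main results}

We begin with the boundary.

\begin{thm}\label{thm:boundary}
Let $\gamma\in(0,2)$ and let $h$ be a free boundary GFF on $\Hh$. Let $O\subset\R$ be open and let $\phi=h+f$, where $f$ is a random continuous function on $\Hh\cup O$. Then almost surely, vaguely on $\Hh\cup O$,
\[
\epsilon^{-d/2}\,\ind_{\{D_\phi(z,\R)<\epsilon\}}\,\mu_\phi(\dd z)\underset{\epsilon\to0}{\longrightarrow}c_\gamma\,\nu_\phi .
\]
The constant is positive and finite. With $g:=h-\gamma\log\max(|\cdot|,1)$, it is given by
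\begin{equation}\label{eq:cgamma}
c_\gamma=\frac4{4-\gamma^2}\,\E\int_{[0,1]\times[1,e]}D_g(z,\R)^{-d/2}\,\mu_g(\dd z).
\end{equation}
\end{thm}

The conclusion passes to fields whose law is absolutely continuous with respect to that of such a $\phi$. It therefore holds for quantum wedges and quantum disks, away from their marked points.

We turn to the bulk setting, where $\lambda=Q-\sqrt{Q^2-2\delta}$. Then $d-a=\lambda/\xi$ is the quantum dimension that \cite{GP22} assigns to an independent set of Euclidean dimension $\delta$.

\begin{thm}\label{thm:curve}
Let $\gamma\in(0,2)$ and let $h$ be a whole-plane GFF. Let $\eta$ be an independent curve that satisfies (A1) and (A2). There is a function $c(\eta)\in(0,\infty)$ of the curve such that, in probability for the vague topology on $\C$,
\[
\epsilon^{-a}\,\ind_{\{D_h(z,X)<\epsilon\}}\,\mu_h(\dd z)\underset{\epsilon\to0}{\longrightarrow}c(\eta)\,\nu_h .
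\]
This function is almost surely invariant under each $\T_s$ and each $\Theta_t$. In particular it is deterministic if one of these two flows is ergodic.
\end{thm}

A formula for $c(\eta)$ is given in \eqref{eq:ceta}. The simplest example is a straight line, for which $\delta=1$ and $\lambda=Q-\sqrt{Q^2-2}$. The main one is SLE.

\begin{thm}\label{thm:sle}
Let $\gamma\in(0,2)$, $\kappa\in(0,8)$ and $\delta=1+\kappa/8$. Let $\eta$ be a chordal SLE$_\kappa$ in $\Hh$ and $\m$ its $\delta$-dimensional Euclidean Minkowski content. Let $\phi$ be an independent zero boundary GFF on $\Hh$ plus a random continuous function. There is a deterministic constant $c_{\gamma,\kappa}\in(0,\infty)$ such that, in probability for the vague topology on $\Hh$,
\[
\epsilon^{-a}\,\ind_{\{D_\phi(z,\eta)<\epsilon\}}\,\mu_\phi(\dd z)\underset{\epsilon\to0}{\longrightarrow}c_{\gamma,\kappa}\lim_{r\to0}r^{\lambda^2/2}e^{\lambda\phi_r(x)}\m(\dd x).
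\]
\end{thm}

For the two values of $\kappa$ that occur in conformal welding, the convergence is almost sure. We use the terminology of \cite{DMS21}.

\begin{prop}\label{prop:matched}
Let $(\Hh,\phi,0,\infty)$ be a quantum wedge of weight $\mathsf w$, and let $\eta$ be an independent chordal SLE$_\kappa$ from $0$ to $\infty$. The following limits hold almost surely, vaguely on $\Hh$.
\begin{enumerate}[label=(\roman*)]
\item If $\kappa=\gamma^2$ and $\mathsf w=4$, then $\epsilon^{-d/2}\ind_{\{D_\phi(\cdot,\eta)<\epsilon\}}\mu_\phi$ converges to $2c_\gamma$ times the quantum length measure of $\eta$.
\item If $\gamma\in(\sqrt2,2)$, $\kappa=16/\gamma^2$ and $\mathsf w=3\gamma^2/2-2$, then $\epsilon^{-d(1-2/\gamma^2)}\ind_{\{D_\phi(\cdot,\eta)<\epsilon\}}\mu_\phi$ converges to a deterministic positive multiple of the quantum natural time measure of $\eta$.
\end{enumerate}
\end{prop}

We do not claim almost sure convergence in Theorems \ref{thm:curve} and \ref{thm:sle}, and we do not treat the critical value $\gamma=2$.

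\section{Area near the boundary}

We work in the boundary setting and identify $x+iy$ with $(x,y)$. For $z\in[-\frac14,\frac14]\times(0,ey_0]$, the set $U_z$ is contained in $\frac12\D$.

\subsection{The expected area}

Let $W:=[0,y_0)\times(y_0,ey_0]$ and
\[
c_\rho:=\frac1{y_0\,b(\gamma-\lambda)}\,\E\int_W\rho^{-a}\,\dd\mu_h .
\]
By (L2), \eqref{eq:sandwich} and H\"older's inequality, any negative power of $\rho$ has a $\mu_h$-integral over a compact subset of $\Hh$ that belongs to $L^p$ for all $p<4/\gamma^2$. In particular $c_\rho<\infty$.

The covariance of $h$ on $\D$ is invariant under horizontal translations. Hence there is a measure $q_\epsilon$ on $(0,ey_0]$ such that $\E M_\epsilon(I\times J)=|I|\,q_\epsilon(J)$ for all intervals $I\subset[-\frac14,\frac14]$.

\begin{lem}\label{lem:mean}
We have $q_\epsilon((0,y_0])\le c_\rho$ for all $\epsilon>0$, and $q_\epsilon((0,y_0])\to c_\rho$ as $\epsilon\to0$. Moreover, there is a constant $A>0$ such that $q_\epsilon((y,y_0])\le C\epsilon y^{-A}$ for all $y\in(0,y_0)$.
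\end{lem}

\begin{proof}
For $t\ge0$, put $k_\epsilon(t):=q_\epsilon((y_0e^{-t},y_0e^{1-t}])=y_0^{-1}e^t\,\E M_\epsilon(e^{-t}W)$. We apply \eqref{eq:scaling} with $x=0$ and $r=e^{-t}$. By (F1), $S$ is Gaussian with mean $-Qt$ and variance $2t$, and is independent of the rescaled field. The weight $e^{t+\lambda S}$ has mean one and turns the law of $S$ into that of $Y_t$. Thus, with $Y$ independent of $h$,
\begin{equation}\label{eq:k}
k_\epsilon(t)=y_0^{-1}\,\E\int_W\chi\big(Y_t+\xi^{-1}\log(\rho/\epsilon)\big)\rho^{-a}\,\dd\mu_h .
\end{equation}
By \eqref{eq:renewal} and dominated convergence, $\int_0^\infty k_\epsilon(t)\,\dd t$ is at most $c_\rho$ and tends to $c_\rho$.

Inserting $\chi(u)\le e^{-\xi u}$ in \eqref{eq:k} gives $k_\epsilon(t)\le C\epsilon\,\E e^{-\xi Y_t}=C\epsilon e^{At}$, where $A:=\xi b+\xi^2$. Summing over the integers $1\le t\le1+\log(y_0/y)$ proves the last claim. Finally, Tonelli's theorem gives
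\[
q_\epsilon((0,y_0])\le\int_0^\infty k_\epsilon(t)\,\dd t\le q_\epsilon((0,y_0])+k_\epsilon(0),
\]
and $k_\epsilon(0)\le C\epsilon$.
\end{proof}

We also need one moment of higher order. Fix $p\in(1,2]$ with $p<4/\gamma^2$, and let $\theta:=(p-1)(1-p\gamma^2/4)\in(0,1)$. If $B(x,r)\subset\D$ and $S=h_r(x)+Q\log r$, then (F1) gives
\begin{equation}\label{eq:theta}
\E e^{p\lambda S}=r^{1+\theta}.
\end{equation}
Let $Z_j\in L^p$ be conditionally independent given a $\sigma$-field $\mathcal F$. The inequality of von Bahr and Esseen \cite{BE65} yields
\begin{equation}\label{eq:vbe}
\E\Big|\sum_j\big(Z_j-\E[Z_j\mid\mathcal F]\big)\Big|^p\le8\sum_j\E|Z_j|^p .
\end{equation}
Whenever we use (F2) below, we take copies $\hh_j'$ of the $\hh_j$, independent of each other and of everything else, and we set
\begin{equation}\label{eq:copies}
h_j':=\mathring h_j+\hh_j',\qquad S_j:=h_r(x_j)+Q\log r .
\end{equation}
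The $h_j'$ are i.i.d.\ copies of $h|_\D$, they are independent of $\mathcal F$, and $h^{x_j,r}=h'_j+(\hh_j-\hh_j')$.

\begin{lem}\label{lem:Lp}
We have $\sup_{\epsilon>0}\E\big[M_\epsilon([0,y_0)\times(0,y_0])^p\big]<\infty$.
\end{lem}

\begin{proof}
Let $1/r\geq2$ be an integer, to be chosen. Put $E_n:=[0,y_0)\times(r^ny_0,y_0]$ and $\Lambda_n:=\sup_\epsilon\|M_\epsilon(E_n)\|_p$. Since $M_\epsilon\le\rho^{-a}\mu_h$, each $\Lambda_n$ is finite. With $x_j:=jy_0r$ for $0\le j<1/r$, we have
\[
M_\epsilon(E_{n+1})=M_\epsilon(E_1)+\sum_jZ_j,\qquad Z_j:=M_\epsilon(x_j+rE_n).
\]
By \eqref{eq:scaling}, (F1) and \eqref{eq:theta}, $\E Z_j^p\le r^{1+\theta}\Lambda_n^p$.

Split the indices into their $40K$ residue classes modulo $40K$. Within a class the discs $B(x_j,r)$ are disjoint, so the $Z_j$ are conditionally independent given the $\sigma$-field $\mathcal F$ of (F2).

We now bound the conditional means. Let $\tau_j:=\sup_{\frac12\D}|\hh_j|$, and let $\tau_*$ be a median of this variable. The event $\{\sup_{\frac12\D}|\hh'_j|\le\tau_*\}$ is independent of $h$ and has probability at least $1/2$. On this event, Lemma \ref{lem:scaling} gives
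\[
Z_j\le e^{\lambda S_j+2\gamma(\tau_j+\tau_*)}M_{\epsilon'}^{h'_j}(E_n)
\]
for an $\mathcal F$-measurable $\epsilon'$. By Lemma \ref{lem:mean}, $\E[Z_j\mid\mathcal F]\le2y_0c_\rho\,e^{\lambda S_j+2\gamma(\tau_j+\tau_*)}$. This bound lies in $L^p$ and does not depend on $n$ or $\epsilon$.

Applying \eqref{eq:vbe} to each class, we get $\Lambda_{n+1}\le C_r+40K(8r^\theta)^{1/p}\Lambda_n$, where $C_r$ does not depend on $n$. Choose $r$ so that the coefficient of $\Lambda_n$ is at most $1/2$. Then $(\Lambda_n)$ is bounded, and we conclude by monotone convergence.
\end{proof}

\subsection{The strong law}

We now show that $M_\epsilon$ and $c_\rho\nu_h$ are both close to the same compensator.

\begin{lem}\label{lem:slln}
Almost surely, $M_\epsilon\to c_\rho\nu_h$ vaguely on $(-\frac14,\frac14)\times[0,\infty)$.
\end{lem}

\begin{proof}
Fix $\tau>0$ and a continuous function $f:\R\to[0,1]$ with compact support in $(-\frac14,\frac14)$. Call an event \emph{rare} if its probability is bounded by a positive power of $\epsilon$ as $\epsilon\to0$. Put
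\[
r:=\epsilon^\beta,\qquad\ell:=r^{\theta/4},\qquad x_j:=j\ell r,\qquad I_j:=[x_j,x_{j+1}),\qquad E:=[0,\ell)\times(0,\ell].
\]
We take $\beta>0$ so small that $(\ell r)^{-\max(A,\,1+\xi Q+\xi^2)}\le\epsilon^{-1/5}$. Only the indices with $f(x_j)>0$ are considered, and there are at most $1/(\ell r)$ of them. Split them into residue classes modulo $\lceil2/\ell\rceil$. Each class has at most $1/r$ elements, and its discs $B(x_j,r)$ are disjoint. We use (F2) and \eqref{eq:copies} in each class, and write $\mathcal F_j$ for the $\sigma$-field of the class of $j$.

\emph{Step 1: independent copies.} Outside a rare event, the following three statements hold.
\begin{enumerate}[label=(\alph*)]
\item $|\hh_j-\hh'_j|\le\tau$ on $B(0,(K+2)\ell)$ for all $j$. Indeed, a harmonic function that vanishes at $0$ is bounded on this disc by $C\ell$ times its supremum on $\frac12\D$, and these suprema have moments of all orders.
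\item $e^{\xi S_j}\ge\epsilon^{1/3}$ for all $j$. This follows from Markov's inequality and $\E e^{-\xi S_j}=r^{-\xi Q-\xi^2}$.
\item $M_\epsilon([-\frac14,\frac14]\times(\ell r,y_0])\le\tau$. This follows from the last bound of Lemma \ref{lem:mean}.
\end{enumerate}
Define
\[
V_j^\pm:=M^{h'_j}_{\epsilon e^{-\xi(S_j\mp\tau)}}(E),\qquad V_j^0:=\nu_{h'_j}([0,\ell)).
\]
When (a) holds, Lemma \ref{lem:scaling} gives
\begin{equation}\label{eq:branching}
\begin{gathered}
e^{-2\gamma\tau}e^{\lambda S_j}V_j^-\le M_\epsilon\big(I_j\times(0,\ell r]\big)\le e^{2\gamma\tau}e^{\lambda S_j}V_j^+,\\
e^{-\lambda\tau}e^{\lambda S_j}V_j^0\le\nu_h(I_j)\le e^{\lambda\tau}e^{\lambda S_j}V_j^0 .
\end{gathered}
\end{equation}

\emph{Step 2: the compensator.} We have $\E[V_j^0\mid\mathcal F_j]=\ell$ and $\E[V_j^\pm\mid\mathcal F_j]=\ell\,q_{\epsilon'}((0,\ell])$, where $\epsilon'=\epsilon e^{-\xi(S_j\mp\tau)}$. When (b) holds, $\epsilon'\le e^{\xi\tau}\epsilon^{2/3}$. Lemma \ref{lem:mean} then shows that, for small $\epsilon$ and all $j$,
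\[
(c_\rho-\tau)\ell\le\E[V_j^\pm\mid\mathcal F_j]\le c_\rho\ell .
\]

\emph{Step 3: the fluctuations.} Let $V_j$ be any of the three families. By Lemma \ref{lem:Lp} and the moments of $\nu_h$, we have $\E[V_j^p\mid\mathcal F_j]\le C$. Applying \eqref{eq:vbe} and \eqref{eq:theta} in each class, we obtain
\[
\Big\|\sum_jf(x_j)e^{\lambda S_j}\big(V_j-\E[V_j\mid\mathcal F_j]\big)\Big\|_p\le C\ell^{-1}r^{\theta/p}\le Cr^{\theta/4}.
\]
So this sum is at most $\tau$ in absolute value, outside a rare event.

\emph{Step 4: conclusion.} Let $\Sigma_\epsilon:=\ell\sum_jf(x_j)e^{\lambda S_j}$. By \eqref{eq:branching} and the previous steps, outside a rare event,
\begin{gather*}
e^{-2\gamma\tau}\big((c_\rho-\tau)\Sigma_\epsilon-\tau\big)\le\sum_jf(x_j)M_\epsilon\big(I_j\times(0,y_0]\big)\le e^{2\gamma\tau}(c_\rho\Sigma_\epsilon+\tau)+\tau,\\
e^{-\lambda\tau}(\Sigma_\epsilon-\tau)\le\sum_jf(x_j)\nu_h(I_j)\le e^{\lambda\tau}(\Sigma_\epsilon+\tau).
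\end{gather*}
Fix $k\ge1$ and let $\epsilon$ run along the sequence $(e^{-n/k})_n$. By the Borel--Cantelli lemma, these inequalities eventually hold, for every rational $\tau>0$. The second line gives $\Sigma_\epsilon\to\int f\,\dd\nu_h$. The first line then gives
\[
\sum_jf(x_j)M_\epsilon\big(I_j\times(0,y_0]\big)\to c_\rho\int f\,\dd\nu_h .
\]
We apply this to a countable dense family of functions $f$. The mesh $\ell r$ tends to $0$, and $M_\epsilon$ eventually gives no mass to each compact subset of $\Hh$. The vague convergence therefore holds along the sequence. Finally, $\epsilon^aM_\epsilon$ is nondecreasing in $\epsilon$, so we can interpolate and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary}]
Apply Lemma \ref{lem:slln} to $h^{0,n}$ for all integers $n\geq1$. By Lemmas \ref{lem:scaling} and \ref{lem:soft}(i), almost surely $M_\epsilon^\phi\to c_\rho\nu_\phi$ vaguely on $\Hh\cup O$, for each $\rho=\rho_K^\pm$. In view of \eqref{eq:sandwich}, it remains to show that the constants $c_{\rho_K^\pm}$ converge to $c_\gamma$.

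Let $W_1:=[0,1)\times(1,e]$, so that $W=y_0W_1$. With $S=h_{y_0}(0)+Q\log y_0$ and primes referring to $h^{0,y_0}$, we have
\[
\int_W\rho^{-a}\dd\mu_h=e^{\lambda S}\int_{W_1}(\rho')^{-a}\dd\mu' .
\]
The weight $y_0^{-1}e^{\lambda S}$ has mean one. By the Cameron--Martin theorem, it shifts $h$ on $\D$ by $-\gamma\log\max(|\cdot|,y_0)$. Under this weight, $h^{0,y_0}$ therefore has the law of $g$ on $y_0^{-1}\D$. Hence
\[
c_\rho=\frac1{b(\gamma-\lambda)}\,\E\int_{W_1}\rho^{-a}\,\dd\mu_g,
\]
where $\rho$ is now computed for $g$. We have $b(\gamma-\lambda)=1-\gamma^2/4$. Lemma \ref{lem:soft}(ii) and domination by $\rho_0^{-a}$ show that the limit as $K\to\infty$ is \eqref{eq:cgamma} and is finite. It is positive because $D_g(z,\R)<\infty$, by (L3).
\end{proof}

\section{Area near a self-similar curve}

We now work in the bulk setting. The local picture of $X$ varies from place to place, so the expected area has no exact product form. We move the mass of $M_\epsilon$ onto $X$ and study its density at a point sampled from $\nu_h$.

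\subsection{The view from a typical point}

For $x\in X$ and $t\in\R$, let
\[
W_{x,t}:=\big\{z\in U:\ |z-x|<2R(z),\ \ y_0e^{-t}<R(z)\le y_0e^{1-t}\big\}.
\]
For $t_0\ge1$, define
\[
\Psi^{t_0}_\epsilon(x):=\int_{t_0}^\infty\dd t\int_{W_{x,t}}\frac{M_\epsilon(\dd z)}{\nu_h(B(z,2R(z)))},\qquad\Psi_\epsilon:=\Psi_\epsilon^1 .
\]
This depends only on $\eta$ and on the field in $B(x,e^{-t_0}/2)$. By Tonelli's theorem, the measure $\Psi^{t_0}_\epsilon\nu_h$ is obtained from $M_\epsilon$ by spreading the mass at $z$ over $B(z,2R(z))$. No mass is lost at points with $R(z)\le y_0e^{-t_0}$. On a bounded set, the largest value of $R$ charged by $M_\epsilon$ tends to $0$ almost surely. This has two consequences. First, $\Psi_\epsilon^{t_0}=\Psi_\epsilon$ on any bounded set when $\epsilon$ is small enough. Second, $M_\epsilon$ and $\Psi_\epsilon\nu_h$ have the same vague limits.

Let $g:=h-\lambda\log|\cdot|$. Its area, distance and chaos are defined on $\C\setminus\{0\}$ through (L1). Let $\pi_{\eta,g}$ be the image under $z\mapsto\xi^{-1}\log\rho(z)$ of the measure
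\[
\ind_{W_{0,0}}(z)\,\frac{\rho(z)^{-a}\,\mu_g(\dd z)}{\nu_g(B(z,2R(z)))},
\]
where $\rho$ is computed for $g$. It depends only on $\eta$ and $g|_{\frac12\D}$. Let $Z=Z(\eta,g)$ be its total mass. Let $\mathcal I$ be the $\sigma$-field of events of $\eta$ that are invariant under the flow $\Theta$, and set
\[
c_\rho(\eta):=\frac{\E[Z\mid\mathcal I]}{b(\gamma-\lambda)} .
\]

Fix a bounded interval $J$. Let $\nu_J$ be the chaos built on the occupation measure of $\eta|_J$, and let $G$ be the covariance of $h$. Girsanov's formula for the chaos (see \cite{BP}), applied conditionally on $\eta$, states that for every measurable $F\ge0$,
\begin{equation}\label{eq:rooted}
\E\int_{\frac12\D}F(x,\eta,h)\,\nu_J(\dd x)=\E\int_J\ind_{\{|\eta(s)|<\frac12\}}F\big(\eta(s),\eta,h+\lambda G(\eta(s),\cdot)\big)\,\dd s .
\end{equation}
The right-hand side defines a finite measure $\wP$ on triples $(\eta,s,h)$, where $h$ now denotes the shifted field. By locality and the absence of atoms in $\nu_h$, the objects attached to the shifted field are those given by (L1) away from $\eta(s)$.

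Under $\wP$, for $t\ge1$, we write
\[
x:=\eta(s),\qquad\eta_t:=\Theta_t\T_s\eta,\qquad g_t:=h^{x,e^{-t}},\qquad S_t:=h_{e^{-t}}(x)-Qt .
\]
From (A1), (F1) and the form of the covariance on $\D$, we get the following.
\begin{enumerate}[label=(S\arabic*)]
\item The law of $\T_s\eta$ under $\wP$ is at most $|J|$ times the law of $\eta$.
\item Given $(\eta,s)$, the process $(S_t)_{t\ge1}$ has the law of $(Y_t)_{t\ge1}$. For each $t\geq1$, the field $g_t|_\D$ is independent of $S_t$ and has the law of $g|_\D$.
\end{enumerate}
Finally, with $u_\epsilon:=\xi^{-1}\log\epsilon$, Lemma \ref{lem:scaling} gives
\begin{equation}\label{eq:Psi}
\Psi_\epsilon^{t_0}(x)=\int_{t_0}^\infty\dd t\int\pi_{\eta_t,g_t}(\dd w)\,\chi(S_t+w-u_\epsilon).
\end{equation}

\begin{lem}\label{lem:constant}
The variable $c_\rho(\eta)$ is integrable, almost surely positive, and almost surely invariant under each $\T_s$. As $K\to\infty$, both $c_{\rho_K^+}(\eta)$ and $c_{\rho_K^-}(\eta)$ converge in $L^1$ to
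\begin{equation}\label{eq:ceta}
c(\eta):=\frac1{b(\gamma-\lambda)}\,\E\bigg[\int_{\{|z|<2R(z),\ 1<R(z)\le e\}}\frac{D_g(z,X)^{-a}\,\mu_g(\dd z)}{\nu_g(B(z,2R(z)))}\ \bigg|\ \mathcal I\bigg],
\end{equation}
which has the same three properties.
\end{lem}

\begin{proof}
\emph{Invariance.} Let $F$ be integrable and $\mathcal I$-measurable. Since $\Theta_t\T_s=\T_{e^{\delta t}s}\Theta_t$, the norm $\|F\circ\T_s-F\|_1$ depends only on the sign of $s$. It tends to $0$ with $s$, as one sees by approximating $F$ with bounded continuous functions of the path. Hence it vanishes.

\emph{Integrability.} Let $E\in\mathcal I$ and $t\ge1$. Apply \eqref{eq:rooted} to the translated curve $w+\eta$ and integrate over $w\in\C$. By (A1), (S2) and the invariance just proved,
\begin{equation}\label{eq:transport}
\frac\pi4|J|\,\E[Z\ind_E]=\int_\C\dd w\;\E\bigg[\ind_E\int_{\frac12\D}\nu_J(\dd x)\int_{W_{x,t}}\frac{\rho(z)^{-a}\,\mu_h(\dd z)}{\nu_h(B(z,2R(z)))}\bigg].
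\end{equation}
All the objects on the right are built from $w+\eta$. The same identity holds with $\rho_0$ in place of $\rho$.

Take $J=[0,1]$ and $t=1$. Exchange the two inner integrals and use $\nu_J\le\nu_h$. The double integral is then at most
\[
\mu_h(\D)\Big(\inf_{z\in\D}D_h\big(z,\partial B(z,y_0/2e)\big)\Big)^{-a}\,\ind_{\{|w|\le1+\sup_{[0,1]}|\eta|\}} .
\]
By (L2) and $\E\sup_{[0,1]}|\eta|^2<\infty$, we obtain $\E Z<\infty$, both for $\rho$ and for $\rho_0$.

\emph{Positivity.} Suppose that $\Pb(E)>0$. The set $X$ has empty interior, $\rho$ is finite on $U$, and $\nu_J=\nu_h$ on $\D$ when $J$ is large enough. Hence the right-hand side of \eqref{eq:transport} is positive for some $J$ and $t$. Thus $\E[Z\mid\mathcal I]>0$ almost surely.

\emph{Limit.} Since $\gamma-\xi a-\lambda=0$, adding a constant to $g$ does not change $Z$. Moreover $(\Theta_t\eta,g^{0,e^{-t}})$ has the law of $(\eta,g)$. Therefore $\E[Z\mid\mathcal I]$ is unchanged if $y_0$ is replaced by $1$ in the definition of $W_{0,0}$. We conclude with Lemma \ref{lem:soft}(ii) and dominated convergence, using $\rho_0$. Finally $c(\eta)\ge c_{\rho_K^+}(\eta)>0$.
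\end{proof}

\subsection{The law of large numbers}

For $t_0\ge1$, let $\mathcal G_{t_0}$ be the $\sigma$-field generated by $\eta$, $s$ and the field outside $B(x,e^{-t_0})$.

\begin{lem}\label{lem:conditional}
The family $(\Psi_\epsilon(x))_{\epsilon>0}$ is uniformly integrable under $\wP$. For each $t_0\ge1$,
\[
\wE\big[\Psi^{t_0}_\epsilon(x)\mid\mathcal G_{t_0}\big]\underset{\epsilon\to0}{\longrightarrow}c_\rho(\eta)\qquad\text{in }L^1(\wP).
\]
\end{lem}

\begin{proof}
\emph{Truncation.} For $L>0$, let $\pi^L$ be the restriction of $\ind_{\{Z\le L\}}\pi_{\eta,g}$ to $[-L,L]$, and let $Z^L$ be its mass. Replace $\pi$ by $\pi^L$ in \eqref{eq:Psi}. By (S1), (S2) and \eqref{eq:renewal}, this changes $\Psi_\epsilon^{t_0}(x)$ by at most
\[
\frac{|J|\,\E[Z-Z^L]}{b(\gamma-\lambda)}
\]
in $L^1(\wP)$. This bound is uniform in $\epsilon$ and tends to $0$ as $L\to\infty$. It therefore suffices to treat the truncated variable.

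Let $\bar\chi(u):=L\sup_{|w|\le L}\chi(u+w)$. This function is bounded and integrable, and vanishes for $u\ge L$. The truncated variable is at most $\int_1^\infty\bar\chi(S_t-u_\epsilon)\,\dd t$. By the Markov property and \eqref{eq:green}, the second moment of this integral is at most $2|J|(\|\bar\chi\|_1/b)^2$. Uniform integrability follows. Also, the conditional expectation of the truncated variable is bounded by $\|\bar\chi\|_1/b$, so convergence in measure will be enough.

\emph{Forgetting the outer field.} We use (F2) for the single disc $B(x,e^{-t_0})$, applied to the unshifted field, and write $\mathring h+\hh$ for the decomposition. Given $\mathcal G_{t_0}$, the increment $S_t-S_{t_0}$ has the law of $Y_{t-t_0}$. It is conditionally independent of $g_t|_\D$, because the covariance between a circle average of $\mathring h$ about $0$ and the value of $\mathring h$ inside that circle is constant.

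The field $g_t$ depends on $\mathcal G_{t_0}$ only through the additive term $\hh(e^{t_0-t}\cdot)$. Multiply this term by a smooth function that is supported in $\D$ and equals $1$ on $\frac12\D$. For $t\geq t_0+2$, the product has Dirichlet norm at most $Ce^{t_0-t}\sup_{\frac12\D}|\hh|$. By the Cameron--Martin theorem, the conditional law of $g_t|_{\frac12\D}$ is within total variation distance $Ce^{t_0-t}(1+\sup_{\frac12\D}|\hh|)$ of its unconditional law, which is that of $g|_{\frac12\D}$.

Replacing the conditional law by the unconditional one thus produces an error of at most
\[
C\Big(1+\sup_{\frac12\D}|\hh|\Big)\int_{t_0}^\infty e^{t_0-t}\,\wE\big[\bar\chi(S_t-u_\epsilon)\mid\mathcal G_{t_0}\big]\,\dd t .
\]
This tends to $0$ by dominated convergence, since $u_\epsilon\to-\infty$. What remains is
\begin{equation}\label{eq:main}
\int_\R\dd u\int_0^\infty\dd t\;p_t(u+u_\epsilon-S_{t_0})\,\Phi(\eta_{t_0+t},u),
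\end{equation}
where $\Phi(\eta,u):=\E\big[\int\pi^L(\dd w)\chi(u+w)\,\big|\,\eta\big]\le\bar\chi(u)$.

\emph{Averaging over scales.} For $y<0$, the function $k_y(t):=b\,p_t(y)$ is a probability density on $(0,\infty)$, by \eqref{eq:green}. Its logarithmic derivative is $(y^2-t-b^2t^2)/(2t^2)$. Hence it is unimodal, and $\sup k_y\to0$ as $y\to-\infty$. Consequently $\|k_y-k_y(\cdot-t')\|_1\le2t'\sup k_y$ for $t'>0$.

Let $F$ be a bounded measurable function of the curve, and let $F_n:=n^{-1}\int_0^nF\circ\Theta_t\,\dd t$. The previous bound and stationarity give
\[
\Big\|\int_0^\infty k_y(t)\,F\circ\Theta_t\,\dd t-\E[F\mid\mathcal I]\Big\|_1\le2n\|F\|_\infty\sup k_y+\big\|F_n-\E[F\mid\mathcal I]\big\|_1 .
\]
By the mean ergodic theorem, the left-hand side tends to $0$ as $y\to-\infty$.

We apply this to $F=\Phi(\cdot,u)$, using (S1) and the independence of $S_{t_0}$ from $(\eta,s)$. The inner integral in \eqref{eq:main} is at most $\bar\chi(u)/b$, so dominated convergence applies in $u$ and in $S_{t_0}$. We find that \eqref{eq:main} converges in $L^1(\wP)$ to
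\[
\frac1b\int_\R\E[\Phi(\cdot,u)\mid\mathcal I]\,\dd u=\frac{\E[Z^L\mid\mathcal I]}{b(\gamma-\lambda)},
\]
evaluated at $\T_s\eta$. Since $\mathcal I$-measurable variables are invariant under $\T_s$, we may evaluate it at $\eta$ instead. It remains to let $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Write $c=c_\rho(\eta)$. Let $f$ be continuous, with $|f|\le1$ and compact support in $\frac12\D$. Put
\[
V_\epsilon^{t_0}:=\int f\,(\Psi_\epsilon^{t_0}-c)\,\dd\nu_J,\qquad\varphi(u):=\max(-1,\min(u,1)).
\]
Almost surely $V_\epsilon^{t_0}=V_\epsilon^1$ for small $\epsilon$. Since $\min(1,u^2)\le u\varphi(u)$, formula \eqref{eq:rooted} gives, for every $t_0\geq1$,
\begin{equation}\label{eq:stein}
\limsup_{\epsilon\to0}\E\min\big(1,(V^1_\epsilon)^2\big)\le\limsup_{\epsilon\to0}\wE\big[f(x)\big(\Psi_\epsilon^{t_0}(x)-c\big)\varphi(V_\epsilon^{t_0})\big].
\end{equation}
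Let $V'_\epsilon$ be the part of the integral $V_\epsilon^{t_0}$ that comes from outside $B(x,2e^{-t_0})$. It is $\mathcal G_{t_0}$-measurable. By Lemma \ref{lem:conditional}, the right-hand side of \eqref{eq:stein} would vanish if $V_\epsilon^{t_0}$ were replaced by $V'_\epsilon$.

The cost of this replacement is at most $\wE[(\Psi_\epsilon(x)+c)\min(2,|V_\epsilon^{t_0}-V'_\epsilon|)]$. For any $L>0$,
\[
|V_\epsilon^{t_0}-V'_\epsilon|\le L\,\nu_J\big(B(x,2e^{-t_0})\big)+\int_{\frac12\D}(\Psi_\epsilon+c)\ind_{\{\Psi_\epsilon+c>L\}}\,\dd\nu_J .
\]
By \eqref{eq:rooted} and uniform integrability, the $\Pb$-expectation of the last integral tends to $0$ as $L\to\infty$, uniformly in $\epsilon$. The law of $(\eta,h)$ under $\wP$ is absolutely continuous with respect to $\Pb$. So this integral also tends to $0$ in $\wP$-measure, uniformly in $\epsilon$. For fixed $L$, the first term tends to $0$ as $t_0\to\infty$, because $\nu_J$ has no atoms. Using uniform integrability once more, we see that the cost tends to $0$ as $t_0\to\infty$, uniformly in $\epsilon$. Hence $V_\epsilon^1\to0$ in probability.

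By (A2), $\nu_J=\nu_h$ on $\D$ when $J$ is large enough. Thus $\Psi_\epsilon\nu_h$, and therefore $M_\epsilon$, converges in probability to $c_\rho(\eta)\nu_h$, vaguely on $\frac12\D$. We apply this to $(\Theta_{-t}\eta,h^{0,e^t})$ for large $t$. By Lemmas \ref{lem:scaling} and \ref{lem:soft}(i), the convergence holds on $\C$. The theorem now follows from \eqref{eq:sandwich} and Lemma \ref{lem:constant}.
\end{proof}

Lemma \ref{lem:soft}(i) can be applied before letting $K\to\infty$. Theorem \ref{thm:curve} therefore also holds on an open set $O$, possibly depending on $\eta$, for any field that differs from $h$ by a continuous function on $O$.

\section{Application to SLE}

\paragraph{Independent SLE curves.}
Let $\kappa\in(0,8)$ and $\delta=1+\kappa/8$. The two-sided whole-plane SLE$_\kappa$ is a curve from $\infty$ to $\infty$ through $0$. Given its part before $0$, its part after $0$ is a chordal SLE$_\kappa$ from $0$ to $\infty$ in the remaining domain $H$. Zhan showed that, when parametrised by its Minkowski content, this curve satisfies (A1) \cite{Z21}, and that $\E|\eta(1)|^p<\infty$ for all $p>-\delta$ \cite{Z19}. Hence (A2) holds as well. The Minkowski content of chordal SLE exists, and a conformal map $\psi$ multiplies it by $|\psi'|^\delta$ \cite{LR15}.

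\begin{proof}[Proof of Theorem \ref{thm:sle}]
Let $\eta$ be the two-sided curve and $h$ an independent whole-plane GFF. Choose a conformal map $\psi:\Hh\to H$ that fixes $0$ and $\infty$ and is determined by $\eta|_{(-\infty,0]}$. Then $\hat\eta:=\psi^{-1}\circ\eta|_{[0,\infty)}$ is, up to parametrisation, a chordal SLE$_\kappa$ independent of $\eta|_{(-\infty,0]}$.

Given $\eta$, write $h$ on $H$ as a zero boundary GFF $h^H$ plus a continuous function. The field $\phi_0:=h^H\circ\psi$ is a zero boundary GFF on $\Hh$, independent of $\eta$. The field $h^H+Q\log|(\psi^{-1})'|$ differs from $h$ by a continuous function on $H$, so Theorem \ref{thm:curve} applies to it. We transport the conclusion to $\Hh$. Areas and distances are covariant by (L1). The chaos is covariant because $\lambda Q-\lambda^2/2=\delta$. This proves the stated convergence for $(\hat\eta,\phi_0)$, with constant $c(\eta)$.

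The limiting chaos is nonzero, so $c(\eta)$ is determined by $(\hat\eta,\phi_0)$. It is therefore independent of $\eta|_{(-\infty,0]}$. On the other hand, $c(\eta)$ is an $L^1$ limit of functions of $\eta|_{[-n,n]}$ and is invariant under $\T_{-n}$. So it is also an $L^1$ limit of functions of $\eta|_{[-2n,0]}$. Hence it is deterministic. A continuous function can be added to $\phi_0$ as before.
\end{proof}

\paragraph{Quantum length.}
Let $\kappa=\gamma^2$. Theorem 1.8 of Sheffield \cite{S16} states that $\eta$ cuts a wedge of weight $4$ into two independent wedges of weight $2$, whose boundary lengths agree along $\eta$. Their common value is the quantum length of $\eta$.

\begin{proof}[Proof of Proposition \ref{prop:matched}(i)]
Let $H$ be one side of $\eta$. Let $\psi:\Hh\to H$ be the conformal map, fixing $0$ and $\infty$, that gives the circle average embedding of this wedge. In this embedding, the field is a free boundary GFF plus a continuous function on $\overline\Hh\setminus\{0\}$. So Theorem \ref{thm:boundary} applies to it.

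Let $f$ be continuous with compact support in $\Hh$. Since $\psi$ extends to a homeomorphism of the closures, $f\circ\psi$ has compact support in $\overline\Hh\setminus\{0\}$. For small $\epsilon$, a point of $H$ in the support of $f$ is within distance $\epsilon$ of $\partial H$ if and only if it is within distance $\epsilon$ of $\eta$. Each side therefore contributes $c_\gamma$ times the integral of $f$ against the quantum length. The curve itself has zero area.
\end{proof}

\paragraph{Quantum natural time.}
Let $\gamma\in(\sqrt2,2)$ and $\kappa=16/\gamma^2$, so that $\lambda=2/\gamma$ and $a=d(1-\kappa/8)<d/2$. Here the area is a sum over the jumps of a L\'evy process, much as in \cite{G19}. We use two known facts.

The first is \cite[Theorem 1.18 and Corollary 1.19]{DMS21}. Parametrise $\eta$ by quantum natural time, and index each component of $\Hh\setminus\eta$ by the time $s$ at which it is cut off from $\infty$. The pairs $(s,\ell_s)$, where $\ell_s$ is the boundary length of the component, form a Poisson process with intensity $k_0\,\dd s\,\ell^{-1-\kappa/4}\dd\ell$, for a constant $k_0>0$. Given this process, the components are independent quantum disks with these boundary lengths.

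The second is the description of the quantum disk in \cite[Theorem 3.4]{ARS}. Let $\hat h$ be the sum of $-\gamma\log|\cdot|$ and a free boundary GFF on $\D$ with zero boundary average. Let $L$ be its total boundary length. Weight the law of the unit boundary length disk by its area, and mark a point sampled from the area measure. Up to a constant factor, the result is the law of $(\D,\hat h-\frac2\gamma\log L,0)$ weighted by $L^{4/\gamma^2-1}$.

Let $A(\epsilon)$ be the area of the set of points within distance $\epsilon$ of the boundary, in a unit boundary length disk.

\begin{lem}\label{lem:disk}
For every $k\in[0,d/2)$, we have $\E A(\epsilon)\le C\epsilon^k$ for all $\epsilon>0$.
\end{lem}

\begin{proof}
Subtracting $\frac2\gamma\log L$ from the field multiplies distances by $L^{-2/d}$. Let $\Delta$ be the $D_{\hat h}$-distance across the annulus $\{\frac14<|z|<\frac12\}$. Then
\[
\E A(\epsilon)\le C\,\E\big[L^{4/\gamma^2-1}\ind_{\{L^{-2/d}\Delta<\epsilon\}}\big]\le C\epsilon^k\,\E\big[L^{4/\gamma^2-1+2k/d}\Delta^{-k}\big].
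\]
The power of $L$ is smaller than $4/\gamma^2$, and $\Delta$ has negative moments of all orders by (L2). H\"older's inequality concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:matched}(ii)]
A disk of boundary length $\ell$ is obtained from a unit one by multiplying areas by $\ell^2$ and distances by $\ell^{2/d}$. Consider the components cut off before time $t$. The total area of their points within distance $\epsilon$ of their boundaries is
\[
N_\epsilon(t)=\sum_{s\le t}\ell_s^2\,A_s\big(\epsilon\,\ell_s^{-2/d}\big),
\]
where the $A_s$ are i.i.d.\ copies of $A$. The process $N_1$ is a subordinator. Let $\Pi$ be its L\'evy measure. Its mean is
\[
c':=\int x\,\Pi(\dd x)=k_0\int_0^\infty\ell^{1-\kappa/4}\,\E A(\ell^{-2/d})\,\dd\ell>0 .
\]
This is finite by Lemma \ref{lem:disk}, used with $k=0$ for small $\ell$ and with $k\in(a,d/2)$ for large $\ell$. The change of variables $\ell=\epsilon^{d/2}\ell'$ shows that $\epsilon^{-a}N_\epsilon(t)$ has the law of $N_1(tu)/u$, where $u:=\epsilon^{-d\kappa/8}$.

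Let $\epsilon$ decrease along a geometric sequence, and let $u_n$ be the corresponding values of $u$. The probability that $N_1$ has a jump larger than $u_n$ before time $tu_n$ is at most $tu_n\Pi((u_n,\infty))$. Once these jumps are removed, $N_1(tu_n)/u_n$ has a mean that tends to $c't$ and variance $tu_n^{-1}\int_{(0,u_n]}x^2\Pi(\dd x)$. The probabilities and the variances are both summable in $n$, since $c'<\infty$. We apply the Borel--Cantelli lemma, then use monotonicity in $\epsilon$ and in $t$. Almost surely, $\epsilon^{-a}N_\epsilon(t)\to c't$ for all $t\ge0$. In particular, the contribution of any single component is $o(\epsilon^a)$.

Now let $f$ be continuous with compact support in $\Hh$. This support is cut off from $\infty$ before some finite time $T$. For small $\epsilon$, a point of the support that lies in a component is within distance $\epsilon$ of $\eta$ if and only if it is within distance $\epsilon$ of the boundary of that component. The closure of the component cut off at time $s$ contains $\eta(s)$. Since $\eta$ is continuous, only finitely many components cut off before $T$ have a Euclidean diameter larger than a given positive number, and these are negligible. By uniform continuity of $f$ and $\mu_\phi(\eta)=0$, we conclude that
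\[
\epsilon^{-a}\int f(z)\,\ind_{\{D_\phi(z,\eta)<\epsilon\}}\,\mu_\phi(\dd z)\longrightarrow c'\int_0^\infty f(\eta(s))\,\dd s .\qedhere
\]
\end{proof}

Comparing Proposition \ref{prop:matched} with Theorem \ref{thm:sle} shows that the quantum length and the quantum natural time are multiples of a chaos on the Euclidean Minkowski content of SLE. For the quantum length, this agrees with a theorem of Benoist \cite{Be18}.

\begin{thebibliography}{99}\small

\bibitem{ARS} M.~Ang, G.~Remy and X.~Sun. FZZ formula of boundary Liouville CFT via conformal welding. \emph{J. Eur. Math. Soc.}, 27, 2025.

\bibitem{BE65} B.~von Bahr and C.-G.~Esseen. Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. \emph{Ann. Math. Statist.}, 36, 1965.

\bibitem{Be18} S.~Benoist. Natural parametrization of SLE: the Gaussian free field point of view. \emph{Electron. J. Probab.}, 23, 2018.

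\bibitem{B17} N.~Berestycki. An elementary approach to Gaussian multiplicative chaos. \emph{Electron. Commun. Probab.}, 22, 2017.

\bibitem{BP} N.~Berestycki and E.~Powell. \emph{Gaussian free field and Liouville quantum gravity}. Cambridge University Press, 2025.

\bibitem{D26} C.~Devlin VI. The coordinate change formula for the Liouville quantum gravity metric holds for all conformal maps simultaneously. arXiv:2603.04640, 2026.

\bibitem{DDDF20} J.~Ding, J.~Dub\'edat, A.~Dunlap and H.~Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES}, 132, 2020.

\bibitem{DFGPS20} J.~Dub\'edat, H.~Falconet, E.~Gwynne, J.~Pfeffer and X.~Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields}, 178, 2020.

\bibitem{DMS21} B.~Duplantier, J.~Miller and S.~Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque}, 427, 2021.

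\bibitem{DS11} B.~Duplantier and S.~Sheffield. Liouville quantum gravity and KPZ. \emph{Invent. Math.}, 185, 2011.

\bibitem{Ga00} D.~Gatzouras. Lacunarity of self-similar and stochastically self-similar sets. \emph{Trans. Amer. Math. Soc.}, 352, 2000.

\bibitem{G19} F.~G.~Ged. Intrinsic area near the origin for self-similar growth-fragmentations and related random surfaces. arXiv preprint, 2019.

\bibitem{GM21} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.}, 223, 2021.

\bibitem{GM21b} E.~Gwynne and J.~Miller. Conformal covariance of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57, 2021.

\bibitem{GP22} E.~Gwynne and J.~Pfeffer. KPZ formulas for the Liouville quantum gravity metric. \emph{Trans. Amer. Math. Soc.}, 375, 2022.

\bibitem{GS24} E.~Gwynne and J.~Sung. The Minkowski content measure for the Liouville quantum gravity metric. \emph{Ann. Probab.}, 52, 2024.

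\bibitem{HM22} L.~Hughes and J.~Miller. Equivalence of metric gluing and conformal welding in $\gamma$-Liouville quantum gravity for $\gamma\in(0,2)$. arXiv preprint, 2022.

\bibitem{LR15} G.~F.~Lawler and M.~A.~Rezaei. Minkowski content and natural parameterization for the Schramm--Loewner evolution. \emph{Ann. Probab.}, 43, 2015.

\bibitem{L19} J.-F.~Le Gall. Brownian disks and the Brownian snake. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 55, 2019.

\bibitem{M24} A.~Metz-Donnadieu. The Hausdorff measure of the boundary of the Brownian disk. arXiv:2411.16541, 2024.

\bibitem{N81} O.~Nerman. On the convergence of supercritical general (C-M-J) branching processes. \emph{Z. Wahrsch. Verw. Gebiete}, 57, 1981.

\bibitem{RV14} R.~Rhodes and V.~Vargas. Gaussian multiplicative chaos and applications: a review. \emph{Probab. Surv.}, 11, 2014.

\bibitem{S16} S.~Sheffield. Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.}, 44, 2016.

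\bibitem{SW16} S.~Sheffield and M.~Wang. Field-measure correspondence in Liouville quantum gravity almost surely commutes with all conformal maps simultaneously. arXiv preprint, 2016.

\bibitem{Z88} U.~Z\"ahle. Self-similar random measures I. Notion, carrying Hausdorff dimension, and hyperbolic distribution. \emph{Probab. Theory Related Fields}, 80, 1988.

\bibitem{Z19} D.~Zhan. Optimal H\"older continuity and dimension properties for SLE with Minkowski content parametrization. \emph{Probab. Theory Related Fields}, 175, 2019.

\bibitem{Z21} D.~Zhan. SLE loop measures. \emph{Probab. Theory Related Fields}, 179, 2021.

\end{thebibliography}

\end{document}
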